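# Upscaling the thermally-driven motion of screw dislocations at fixed temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Kinetic Monte Carlo model of straight screw dislocations in a periodic square lattice, in which dislocations hop, and dipoles nucleate and annihilate, across every bond. This is the reversible dynamics of the two-dimensional lattice Coulomb gas. At fixed temperature the crystal contains a positive density of thermal dipoles of all sizes. For every sufficiently low temperature, and along a geometric sequence of system sizes, we prove that finitely many unpaired dislocations moving through this gas converge under diffusive scaling to stochastic Discrete Dislocation Dynamics, for as long as they remain apart. The Peach–Köhler force is reduced by a dielectric factor, and the mobility is constant, isotropic and strictly positive. The main tool is a covariance inequality for the Kosterlitz–Thouless phase, obtained by exchanging neutral clusters between two copies of the system.

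## 1. Introduction

Crystals deform plastically through the motion of dislocations. On mesoscopic scales this motion is modelled by Discrete Dislocation Dynamics, in which each dislocation responds to the Peach–Köhler force with a prescribed mobility. Hudson [12] derived such a law for screw dislocations from a Kinetic Monte Carlo (KMC) model, in a regime where the inverse temperature $\beta$ is proportional to the size $n$ of the crystal. He predicted that at fixed temperature randomness should survive on the diffusive time scale [12, §3.7].

The model of [12] forbids the nucleation of dipoles. This is reasonable when $\beta$ grows with $n$, but at fixed temperature a crystal contains of order $n^2$ dislocations. In this work we keep $\beta$ fixed, allow nucleation and annihilation everywhere, and prove that the unpaired dislocations converge to the solution of
$$dX_i=-\beta\kappa D\,\partial_iW(X)\,dt+\sqrt{2D}\,dB_i .\tag{1.1}$$
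Here $W$ is the renormalised energy, $\kappa$ is the effective shear modulus, $D>0$, and the $B_i$ are independent planar Brownian motions.

### 1.1. Motion laws for topological defects

Equation (1.1) is the vortex equation on which Ambegaokar, Halperin, Nelson and Siggia [2] based the dynamical theory of the Kosterlitz–Thouless phase [16]. Its deterministic counterpart has been derived from the Ginzburg–Landau flow [14, 17] and from discrete minimising movements [1]. Hudson, van Meurs and Peletier [13] compared lattice random walks with an SDE, for a conserved number of dislocations with regularised interaction. As far as we know, no motion law has been derived in the presence of thermal dipoles.

### 1.2. The dipole gas

The equilibrium gas has been analysed by multiscale expansion [10] and by the renormalisation group [5, 9, 19, 20]. These methods work in dual variables and do not control the dynamics. There are three obstacles. Dipoles interact through a non-summable potential. Large dipoles relax arbitrarily slowly. Finally, a frozen configuration of dipoles creates a logarithmically correlated potential, so diffusive motion requires the gas to rearrange on every scale.

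### 1.3. Exchanging contours

We decompose two independent configurations jointly into separated neutral clusters, called contours. We then condition on everything except the allocation of each cluster between the two copies. What remains is an Ising system which can be controlled in *every* external field, and this yields covariance inequalities for the local dynamics.

Several ingredients are borrowed. The contours adapt those of Fröhlich and Spencer [10] and the "islands" of Gács, as presented in [7]. Exchanging clusters between copies follows Sheffield [21]. The Ising estimate combines the auxiliary field of Bauerschmidt and Bodineau [4], the Helffer–Sjöstrand representation [11, 18], and weighted singular integrals as in [6]. The mobility is identified in the spirit of [15, 23].

### 1.4. Structure and notation

Section 2 describes the lattice and its dislocation configurations, and §3 states the results. The main estimates occupy §4 and §5. The two theorems are proved in §6 and §7.

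The constants $c,C$ are absolute. So are the exponents $K,Q$, which may be taken as large as required; the threshold $\beta_0$ is chosen last. Constants in $\lesssim$ and $O(\cdot)$ may also depend on $\beta$, the rates, the number of dislocations and their region of motion. Throughout, $n$ is large.

| Symbol | Description |
|---|---|
| $\xi_q$, $H(q)$, $\mu$ | Field, energy and Gibbs measure |
| $\ell_k,N_k,r_k,R_k$ | Diameter, mass, zone radius and isolation distance at level $k$ |
| $\Omega_x$, $\mu_x$ | Configurations with unpaired dislocations at $x$, and their law |
| $\nu_{A,f}$ | Dipole gas which avoids $A$, in the field $f$ |
| $c_e$, $Y_e$ | Rate of a move, and the displacement it causes |
| $t^*$ | Local cost of exchanging contours |

## 2. Preliminaries

### 2.1. Calculus on the lattice

Dislocations occupy the points of the dual lattice $\mathbb T=(\mathbb Z/n\mathbb Z)^2$. Distances are in the maximum norm, and $B(y,s)$ is the square of radius $s$. A *flow* is an antisymmetric function on oriented edges. We write $\mathbf d$ for the gradient and $\boldsymbol\delta$ for its adjoint. For a flow $g$, let $|g|$ be its $\ell^2$ norm, $|g|_B$ its norm on $B$, and $|g|_w^2=\sum wg^2$.

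Let $G$ be the mean-zero Green's function of $\boldsymbol\delta\mathbf d$, and $\mathcal G$ that of $-\Delta$ on $\mathbb R^2/\mathbb Z^2$. It is standard that $G(n\,\cdot)\to\mathcal G$ in $C^1$ away from $0$, and that
$$|\nabla^jG(y)|\le C(1+|y|)^{-j}\ \ (1\le j\le3),\qquad \Big|\nabla G(y)+\frac{y}{2\pi|y|_2^2}\Big|\le \frac C{|y|^{2}}+\frac{C|y|}{n^{2}}.\tag{2.1}$$
For a neutral charge $q$, that is, one with sum zero, put $\xi_q=\mathbf dGq$ and $\|q\|=|\xi_q|$. The *mass* of $q$ is $\sum|q|$. We use three more standard facts.

**(F1)** Let $\gamma$ be neutral, of mass $N$, and supported in a square of radius $s$. Then $\|\gamma\|^2\le CN^2\log2s$, and $\gamma=\boldsymbol\delta\mathsf m$ for a flow supported in that square with $|\mathsf m|\le C\|\gamma\|$. Any flow with divergence $\gamma$ on the doubled square has norm at least $c\|\gamma\|$ there.

**(F2)** If $g$ is *harmonic* (divergence-free and curl-free) on $B(y,s)$, then $\max_{B(y,s/2)}|g|\le Cs^{-1}|g|_{B(y,s)}$.

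**(F3)** The projection $\Pi=\mathbf dG\boldsymbol\delta$ is a Calderón–Zygmund operator. It is bounded on $\ell^2(w)$ when $w$ is a quotient of two $A_1$ weights, with norm depending only on their constants. Sums of functions $(s+|\cdot-z|)^{-\alpha}$, with $s\ge1$ and $0<\alpha\le1$, are $A_1$ weights with absolute constants. So is $(\mathcal M\varphi)^{1/4}$, where $\mathcal M$ is the maximal operator [22, Ch. V].

### 2.2. Energy and the dual model

A configuration is a neutral $q:\mathbb T\to\mathbb Z$, which records the Burgers vectors. Its energy $H(q)=\frac12\|q\|^2$ is the least anti-plane elastic energy of a strain containing these dislocations [3, 12]. The Gibbs measure is $\mu(q)\propto e^{-\beta H(q)}$.

**Proposition 2.1.** *There is an integer $L\ge2$ such that, for large $\beta$, the following hold along $n=L^N$, with a constant $\kappa=1-O(e^{-c\beta})$.*

1. *$\mu[e^{\langle g,q\rangle}]\le e^{|\mathbf dg|^2/2\beta}$ for every $g$.*
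2. *If $g$ is smooth and $|\mathbf d(g_n-g(\cdot/n))|\to0$, then $\log\mu[e^{-\beta\langle g_n,q\rangle}]\to\frac12\beta(1-\kappa)\int|\nabla g|^2$.*
3. *The finite-dimensional marginals of $\mu$ converge.*

*Proof.* Let $\phi$ be the Discrete Gaussian model, with values in $2\pi\mathbb Z$ and weight $e^{-|\mathbf d\phi|^2/2\beta}$. Poisson summation shows that a shifted Gaussian lattice sum is at most the centred one, which gives (1). It also gives
$$\mu[e^{i\langle g,q\rangle}]=e^{-|\mathbf dg|^2/2\beta}\,\mathbb E\,e^{\langle\mathbf dg,\mathbf d\phi\rangle/\beta}.$$
Let $f_n$ be $-n^{-2}(\Delta g)(\cdot/n)$ minus its mean. By [5, Theorem 1.1], whose temperature is $\beta/4$, we have $\log\mathbb Ee^{\langle f_n,\phi\rangle}\to\frac12\beta\kappa\int|\nabla g|^2$. Thus $\langle Gf_n,q\rangle$ is asymptotically Gaussian, and (2) follows from (1). For finitely supported $f$ of sum zero, $\mathbb Ee^{\langle f,\phi\rangle}$ converges as a consequence of Sheffield's uniqueness theorem [21]; see [19, §1.1.1] and [20, §2.1.3]. This gives (3). ∎

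From now on $n=L^N$.

### 2.3. Dislocation configurations

Define
$$N_k=2^k\beta,\qquad\ell_0=1,\qquad r_k=N_k^{12}\ell_k,\qquad R_k=N_k^{12}r_k,\qquad\ell_{k+1}=5R_k .$$
Then $\lambda_k:=\log(\ell_{k+1}/\ell_k)$ is comparable to $k+\log\beta$, and $\log\ell_k\le N_k$. Let $k_n$ be the largest $k$ with $\ell_{k+1}\le n^{1/10}$. A set of charges *fits level $k$* if its diameter is at most $\ell_k$ and its mass is at most $N_k$.

Given a set $A$ of *marked* points, we *prune* $q$ as follows. Start from $A\cup\operatorname{supp}q$. In round $k=0,\dots,k_n$, delete every unmarked neutral set which fits level $k$ and is farther than $R_k$ from all other surviving points.

The deleted sets, with their charges, are the *contours* of level $k$. The *anchor* of a contour is its lexicographically first point. What survives is the *residue*. We prune $\mathbb Z^2$-valued configurations in the same way, adding the masses and the energies of the two components.

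**Lemma 2.2.** *Split $A\cup\operatorname{supp}q$ into parts $S_0\supset A,S_1,S_2,\dots$, where for $j\ge1$ the part $S_j$ is neutral and fits a level $k_j\le k_n$. Put $k_0=\infty$. If $\operatorname{dist}(S_i,S_j)>R_{k_i\wedge k_j}$ for $i\ne j$, then each part is pruned as if the others were absent, and for $j\ge1$ the part $S_j$ has disappeared after round $k_j$.*

*Proof.* Inductively, the parts present in round $k$ have $k_j\ge k$, so they are more than $R_k$ apart. What is left of $S_j$ in round $k_j$ is neutral, and is deleted. ∎

Call a family of contours *compatible* if contours of levels $k,l$ are more than $R_{k\wedge l}$ apart. It *avoids* a set if each contour of level $k$ is farther than $R_k$ from that set. By the lemma, a configuration is the same thing as a residue together with a compatible family avoiding $A$ and the residue. The level of a contour is the least level it fits.

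The *closure* of a set $S$ is the family built by adding, in increasing order of level $l$, the contours within $R_l$ of $S$ or of a contour already added. Its members lie within $2R_l$ of $S$. All other contours avoid both $S$ and the closure.

Fix $b_1,\dots,b_m\in\{\pm1\}$ with sum zero. Let $\mathcal X$ be the set of $m$-tuples of distinct points of $\mathbb R^2/\mathbb Z^2$. We identify tuples which differ by relabelling equal signs, so that all sets and functions on $\mathcal X$ are symmetric. Fix smooth open sets $U\Subset U_1\Subset U_2\Subset\mathcal X$.

For a lattice point $x\in n\overline{U_2}$, we write $q\in\Omega_x$, or $X(q)=x$, if the residue of $q$ with no marks is $\rho=\sum_i\rho_i$, where the *core* $\rho_i$ fits level $k_n$, has total charge $b_i$, and has first point $x_i$. Put $\mu_x=\mu(\,\cdot\,|\Omega_x)$ and $\rho^\circ=\sum_ib_i\mathbb 1_{x_i}$.

## 3. Main Results

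### 3.1. Free energy

The renormalised energy is $W(x)=\sum_{i<j}b_ib_j\mathcal G(x_i-x_j)$.

**Theorem 3.1.** *There is an absolute constant $\beta_0$ such that, for $\beta\ge\beta_0$, there are constants $z_n>0$ with*
$$\mu(\Omega_x)=z_n\big(e^{-\beta\kappa W(x/n)}+o(1)\big)\quad\text{uniformly for }x\in nU_2 .$$

*Strategy of proof.* A weighted covariance inequality decouples the neighbourhood of each dislocation from the macroscopic field. Proposition 2.1 evaluates the contribution of the latter.

### 3.2. KMC model for dislocation motion

Slip across an oriented edge $e$ changes $q$ to $q^e=q+\boldsymbol\delta\mathbb 1_e$. Depending on $q$, this moves a dislocation, nucleates a dipole or annihilates one. It occurs at rate $c_e(q)=a(H(q^e)-H(q))$, where
$$a(s)=e^{-\beta s}a(-s),\qquad 1\wedge e^{-\beta s}\lesssim a(s)\lesssim1,\qquad\log a\text{ is Lipschitz}.$$
The resulting process $q_t$ is reversible with respect to $\mu$.

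Metropolis and heat-bath rates are allowed. So are Arrhenius rates $e^{-\beta\mathcal B(s)}$, with $\mathcal B(s)=(s+\frac14)^2$ for $|s|\le\frac14$ and $\mathcal B(s)=s\vee0$ otherwise. To first order this barrier has the form $c_0+\frac12s$ found in [12].

### 3.3. Asymptotics for the KMC model

**Theorem 3.2.** *Let $\beta\ge\beta_0$. There is $D\in(0,\infty)$, depending only on $\beta$ and $a$, with the following property. Suppose that the law of $q_0$ has density bounded uniformly in $n$ with respect to $\mu(\,\cdot\,|X\in nU)$, and that $X(q_0)/n$ converges in law. Then the process $X(q_{n^2t})/n$, stopped when it first fails to lie in $U$, converges in law in the Skorokhod topology to the solution of (1.1) stopped on $\partial U$.*

The constant $D$ is given by the variational formula (7.5).

*Strategy of proof.* Proposition 5.3 bounds covariances by the Dirichlet form of the process, which gives $D>0$. It also allows any function of bounded energy to be replaced by one which depends only on the charges near the dislocations. This identifies the mobility through a cell problem.

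### 3.4. Remarks on the model

The position $X$ is not that of a tagged particle, since a core continually exchanges charges with passing dipoles. The mobility $\beta D$ is linear and isotropic, in contrast with the mobilities of [12].

As in [12], the KMC model is our starting point, and we stop before unpaired dislocations collide. We do not derive the model from atomistic Langevin dynamics. The restriction to $n=L^N$ comes from Proposition 2.1.

## 4. Contour estimates

### 4.1. Energy and entropy

Let $A$ consist of at most $m$ points at mutual distances at least $n^{1/2}$. Let $J$ be a neutral configuration, with values in $\mathbb Z$ or $\mathbb Z^2$, from which nothing is deleted when $A$ is marked. Call $J$ *small* if $A\cup\operatorname{supp}J$ is a union of $|A|$ sets fitting level $k_n$, and *large* otherwise. Put
$$\sigma_J=(1+\|J\|^2)\log\beta.$$
Contours with their anchor marked are small, as are the differences $\rho_i-b_i\mathbb 1_{x_i}$ with $x_i$ marked. In the latter case we measure mass before the subtraction, which does not affect the estimates.

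**Lemma 4.1.** *(i) If $A=\{y\}$, at most $e^{C\sigma}$ small $J$ have $\sigma_J\le\sigma$. The least level $k$ fitted by $A\cup\operatorname{supp}J$ satisfies $\ell_{k+1}\le e^{C\sigma_J}$.*

*(ii) For any absolute $c>0$, $\sum_{J\text{ large}}e^{-c\beta\|J\|^2}\lesssim n^{-K}$.*

*Proof.* Partition $A\cup\operatorname{supp}J$ into the least possible number $P_l$ of pieces of diameter at most $\ell_l$. Let $I_l$ count the pieces which are farther than $R_l$ from all others, and let $I_l'$ count those among them with non-zero charge. With $N$ the mass of $J$,
$$\|J\|^2\ge\tfrac18N,\qquad\|J\|^2\ge\tfrac18\sum_lI_l'(\lambda_l-C).\tag{4.1}$$
The first bound follows from $J=\boldsymbol\delta\xi_J$. For the second, consider a square of radius $s\in[2\ell_l,R_l/3]$ about an isolated charged piece. A flux of at least one crosses its $8s+4$ boundary edges. These sets of edges are disjoint for different radii, pieces and levels.

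The non-isolated pieces can be grouped into stars of at least two pieces, each of diameter at most $3\ell_l+2R_l\le\ell_{l+1}$. Hence
$$P_{l+1}\le\tfrac12(P_l+I_l).\tag{4.2}$$
Since nothing is deleted, $I_l\le|A|+I_l'+N/N_l$. Put $a_l=P_l-|A|$. Using $\lambda_{l+1}\le\frac32\lambda_l$, we obtain $\sum_{l\le k_n}\lambda_la_l\le C\sigma_J$.

To encode $J$, list for decreasing $l$ the grid squares of side $\ell_l$ which meet its support, omitting the nine around each marked point. There are at most $4a_l$ of these, chosen among $CP_{l+1}e^{2\lambda_l}$ candidates. This gives at most $\exp(C\lambda_la_l+C|A|)$ choices, and only one if $a_l=0$. At the top level there are at most $n^{8a_{k_n}}\le e^{C\sigma_J}$ choices, since $a_l$ is non-increasing. The charges contribute a factor $C^{N+|A|}$. The count is therefore $e^{C\sigma}$ when $|A|=1$, and $e^{C\sigma}n^{o(1)}$ in general.

If the set does not fit level $k-1$, then either $a_l\ge1$ for all $l<k$, or its mass exceeds $N_{k-1}$. In both cases $\log\ell_k\le C\sigma_J$, which proves (i). Likewise, a large $J$ has $\sigma_J\ge c\log n$, which proves (ii). ∎

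**Lemma 4.2.** *(i) If a compatible family $\Gamma$ avoids the support of a neutral charge $J$, then $\|J+\sum_\Gamma\gamma\|^2$ lies within a factor $1\pm\beta^{-20}$ of $\|J\|^2+\sum_\Gamma\|\gamma\|^2$.*

*(ii) On $\Omega_x$, $\|\rho\|^2-\|\rho^\circ\|^2\ge c\|\rho-\rho^\circ\|^2-O(1)$.*

*Proof.* (i) Let $g_k$ be the field of $J$ and of the contours of level at least $k$. With $\mathsf m_\gamma$ from (F1), and sums over level $k$,
$$|g_k|^2-|g_{k+1}|^2-\sum\|\gamma\|^2=\sum\langle\mathsf m_\gamma,g_k-\xi_\gamma+g_{k+1}\rangle .$$
The second flow in each bracket is harmonic on a square of radius $R_k/4$ about $\gamma$, and these squares are disjoint. By (F2), the right side is at most $CN_k^{-24}(|g_k|^2+|g_{k+1}|^2+\sum\|\gamma\|^2)$ in modulus. Iterate over $k$.

(ii) Let $k$ be the least level fitted by $\rho_i$, let $N$ be its mass, and let $E_i$ be the squared norm of $\xi_\rho$ on $B(x_i,2\ell_k)$. Partition the core as above. If $l<k$ and $N_l\ge N$, then $P_l\ge2$ and every isolated piece is charged. If also $I_l\le1$, then (4.2) halves $P_l-1$. Thus $I_l'\ge2$ for all but $2\log_2N+2$ levels below $k$.

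Since $\lambda_k\lesssim1+\sqrt{\log\ell_k}$, the proof of (4.1) gives $E_i\ge N/8$ and $E_i\ge\frac15\log\ell_k-O(1+\log^2N)$. Therefore
$$\tfrac1{2\pi}\log\ell_k\le\tfrac9{10}E_i+O(1).$$
Let $u_i$ be $G(\cdot-x_i)$ truncated above at its minimum over $B(x_i,2\ell_k+1)$, and put $u=\sum b_iu_i$. Apply (2.1) to
$$\|\rho\|^2=|\xi_\rho-\mathbf du|^2+2\langle\rho,u\rangle-|\mathbf du|^2.$$
The first term is at least $(1-o(1))\sum E_i-o(1)$. The other two are together at least $\|\rho^\circ\|^2-\frac9{10}\sum E_i-O(1)$. Finally, (F1) gives $\|\rho-\rho^\circ\|^2\le C\sum E_i+O(1)$. ∎

### 4.2. Spin systems

A *spin system* is a finite set of *nodes* $j$. Each has a level $k_j$, an anchor $y_j$ and a real neutral charge $\gamma_j$. The sets $\{y_j\}\cup\operatorname{supp}\gamma_j$ fit their levels and are more than $R_{k_i\wedge k_j}$ apart. We write $\ell_j,r_j,R_j,N_j$ for the scales at level $k_j$. By (F1), $\gamma_j=\boldsymbol\delta\mathsf m_j$, with $\mathsf m_j$ supported in $B(y_j,\ell_j)$ and $|\mathsf m_j|^2\le C\|\gamma_j\|^2\le CN_j^3$.

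Put $B_j=B(y_j,R_j/4)$, and let $B_j^+$ be a slightly larger closed square with integer corners. Induction on the level shows the following.

**(G)** Each connected component of a union of squares $B_j^+$ has a unique node $j$ of highest level, and lies in $B(y_j,R_j/3)$.

The *zone* $Z_i$ is the set of edges in the component of $B(y_i,r_i)\cup\bigcup_{k_j<k_i}B_j^+$ containing $y_i$. It lies in $B(y_i,2r_i)$. Zones are nested or disjoint, and $Z_j\subsetneq Z_i$ implies $B_j^+\subset Z_i$.

A *domain* $O$ is either $\mathbb T$ with all its nodes, or a zone with the nodes whose zones it properly contains. Let $1-\Pi_O$ be the orthogonal projection onto divergence-free flows supported in $O$. For spins $s_j=\pm1$ and arbitrary real $h_j$, consider the probability measure proportional to
$$\exp\big(-\tfrac\beta2|\Pi_O\mathsf M|^2+h\cdot s\big),\qquad\mathsf M=\sum s_j\mathsf m_j .\tag{4.3}$$
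If $O=Z_i$ and the node $i$ is included as well, we call (4.3) a *zone measure* and write $\mathsf M_{Z_i}$ for $\mathsf M$.

A weight $w$ is *admissible* if $\Pi_O$ has norm at most $C$ on $\ell^2(w)$, and $w$ varies by at most a factor $C$ on each maximal zone of $O$. In $Z_i$, the weight $\ell_i+|\cdot-y_i|$ is admissible. Indeed, by (F2) and symmetry, the block of $\Pi_{Z_i}$ between dyadic annuli of radii $s<s'$ has norm at most $Cs/s'$, and Schur's test applies.

**Lemma 4.3.** *Every zone measure on $Z=Z_i$ satisfies:*

*(a) $\operatorname{Var}\langle g,\mathsf M_Z\rangle\le r_i^2\max_Z|g|^2$ for every flow $g$;*

*(b) $\operatorname{Var}\langle g,\mathsf M_Z\rangle\le\beta^{-8}|g|_Z^2$ if $g$ is harmonic on $Z$;*

*(c) denoting the measure by $\nu$, and by $s^j$ the result of flipping $s_j$,*
$$\operatorname{Var}V\le C_Z\sum_{j,s}\big(\nu(s)\wedge\nu(s^j)\big)\big(V(s^j)-V(s)\big)^2,$$
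*where $C_Z$ is the maximum of $\prod_jCe^{\|\gamma_j\|^2}$ over chains of nested zones contained in $Z$, including $Z$.*

**Lemma 4.4.** *In any domain, the spins (4.3) can be coupled with a random flow $\omega$, given which the maximal zones $Z$ are independent and carry zone measures. Order these zones. Let $F_Z$ be the corresponding martingale differences of $F(s)$ given $\omega$, and let $E_Z$ average over the spins of $Z$ given everything else. Then*
$$\operatorname{Cov}(F,V)=\sum_Z\mathbb E\big[(F_Z-\beta\langle v,\zeta_Z\rangle)(V-E_ZV)\big].\tag{4.4}$$
*Here $\zeta_Z$ is a flow on $Z$ depending on its spins, with $|\zeta_Z|\le|\mathsf M_Z|$. The flow $v=v(\omega)$ satisfies, for every $\omega$ and every admissible $w$,*
$$|v(\omega)|_w^2\le\sum_Zw(y_Z)\,\mathcal K\big[\mathbb E(F_Z^2\,|\,\cdot)\big](\omega),\tag{4.5}$$
*where $\mathcal K$ is a Markov kernel preserving the law of $\omega$. Moreover,*
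$$\operatorname{Cov}(F,V)^2\le C\sum_Zw(y_Z)\,\mathbb E(F-E_ZF)^2\ \sum_Zw(y_Z)^{-1}\mathbb E(V-E_ZV)^2 .\tag{4.6}$$

Say that $g^*$ *dominates* a flow $g$ if $\max_{Z_j}|g|\le CR_j^{-1}|g^*|_{B_j}$ for every maximal zone $Z_j$. By (F2), a flow which is harmonic on the squares $B_j$ dominates itself. Squares $B_j$ of equal level are disjoint. Hence, if $w$ also varies by at most a factor $C$ on each $B_j$, then (a) and (4.6) give
$$|\operatorname{Cov}(\langle f,\mathsf M\rangle,\langle g,\mathsf M\rangle)|\le\beta^{-20}|f^*|_w|g^*|_{1/w}.\tag{4.7}$$

*Proof of Lemmas 4.3 and 4.4.* We use induction on the level.

*From the maximal zones to the domain.* Let $\omega$ range over the divergence-free flows in $O$, and give $(s,\omega)$ the weight
$$\exp\Big(-\tfrac\beta2|\omega|^2-\sum_Z\big(\tfrac\beta2|\Pi_Z\mathsf M_Z|^2+\beta\langle\omega,\Pi_Z\mathsf M_Z\rangle\big)+h\cdot s\Big).$$
The flows $\Pi_Z\mathsf M_Z$ have disjoint supports and $\Pi_O\Pi_Z=\Pi_O$, so integrating out $\omega$ gives (4.3).

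Let $\zeta_Z$ be the orthogonal projection of $\Pi_Z\mathsf M_Z$ onto the restrictions to $Z$ of divergence-free flows. For such a flow $g$ we have $\langle g,\zeta_Z\rangle=\langle\Pi_Zg,\mathsf M_Z\rangle$, and $\Pi_Zg$ is harmonic on $Z$. By (b), $\operatorname{Cov}(\zeta_Z|\omega)\le\beta^{-8}$ as a matrix.

The marginal energy of $\omega$ has Hessian $\beta-\beta^2(1-\Pi_O)\bigoplus_Z\operatorname{Cov}(\zeta_Z|\omega)$. The second term has norm at most $C\beta^{-6}$ on every admissible $\ell^2(w)$. Let $P_t$ be the semigroup of the associated Langevin diffusion, and let $\bar F=\mathbb E[F|\omega]$. Differentiating the stochastic flow gives, pointwise,
$$|\nabla P_t\bar F|_w\le e^{-\beta t/2}P_t|\nabla\bar F|_w,\qquad\nabla\bar F=-\beta(1-\Pi_O)\sum_Z\operatorname{Cov}(F_Z,\zeta_Z|\omega).$$
So $v=\int_0^\infty\nabla P_t\bar F\,dt$ satisfies (4.5) with $\mathcal K=\frac\beta2\int_0^\infty e^{-\beta t/2}P_t\,dt$. Now
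$$\operatorname{Cov}(F,V)=\mathbb E\operatorname{Cov}(F,V|\omega)+\mathbb E\langle v,\nabla\bar V\rangle,$$
which is (4.4). Cauchy–Schwarz gives (4.6).

*Adding the central spin.* Let $Z=Z_i$, $w=\ell_i+|\cdot-y_i|$ and $\tilde{\mathsf m}=\Pi_Z\mathsf m_i$. This flow is harmonic on the squares $B_j$ of the lower nodes, and $|\tilde{\mathsf m}|_w^2\le C\ell_iN_i^3$. Setting $s_i=t\in[-1,1]$ gives a measure $\nu_t$ of the form (4.3) on the domain $Z$, and
$$\partial_t\nu_t[F]=-\beta\operatorname{Cov}_t(F,\langle\tilde{\mathsf m},\mathsf M\rangle).$$
Decompose the variance according to $s_i$ and apply (4.7). For $g^*\ge|g|$ dominating $g$, with norms taken on $Z$,
$$\operatorname{Var}\langle g,\mathsf M_Z\rangle\le\beta^{-20}|g^*|^2+C\ell_iN_i^3|g^*|_{1/w}^2 .$$
Taking $g^*=\max_Z|g|$ gives (a). If $g$ is harmonic, then $|g|_{1/w}^2\le C|g|_Z^2/r_i$ by (F2), and this gives (b).

For (c), let $\theta$ be the total mass of $\nu_1\wedge\nu_{-1}$. It is at least half the squared Hellinger affinity, so
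$$\theta\ge\tfrac12\exp\big(-\beta^2\sup_t\operatorname{Var}_t\langle\tilde{\mathsf m},\mathsf M\rangle\big)\ge\tfrac12e^{-\|\gamma_i\|^2}.$$
Expectations under $\nu_{\pm1}$ and under $\theta^{-1}(\nu_1\wedge\nu_{-1})$ differ by at most $(\operatorname{Var}_{\pm1}/\theta)^{1/2}$. Hence $\operatorname{Var}V$ is at most $4/\theta$ times the sum of $\mathbb E\operatorname{Var}(V|s_i)$ and the term $j=i$ in (c). Bound the conditional variance by (4.6) with $w=1$, followed by (c) in the lower zones. Averaging over $\omega$ is permitted because the minimum is concave. ∎

### 4.3. A Peierls estimate

Let $A\subset\{x_1,\dots,x_m\}$. A gradient flow $f$ is *moderate* if
$$|f|\le f^*:=C(1+\operatorname{dist}(\cdot,A))^{-1}+n^{-9/10}\quad\text{pointwise}.$$
Let $\nu_{A,f}$ be the probability measure, on sums $q$ of compatible families avoiding $A$, with weight $e^{-\beta H(q)-\beta\langle f,\xi_q\rangle}$. Denote its partition function by $\Xi(A,f)$. Under $\mu_x$, conditionally on $\rho=\rho^\circ$, the contours have law $\nu_{x,f}$ with $f=\xi_{\rho^\circ}$.

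Fix a family $\mathcal C$ up to the signs of its contours. The signs form a spin system, with partition function $\Xi_{\mathcal C}(f)$, and they have mean zero when $f=0$. Let $g=\sum_ag_a$ be a sum of gradient flows, and put $w_a=s_a+|\cdot-z_a|$, where $\mathcal C$ avoids the points $z_a$. Integrating (4.7) twice gives
$$\Big|\log\frac{\Xi_{\mathcal C}(f+g)}{\Xi_{\mathcal C}(f)}\Big|\le\beta^{-18}\Big(|g^*|^2+\sum_a|g_a^*|_{w_a}|f^*|_{1/w_a}\Big).\tag{4.8}$$
Suppose that $g_a=\xi_{J_a}$, where $J_a$ is supported in $B(z_a,s_a)$ and off the squares $B_j$, and $s_a\le n^{1/10}$. Then $g_a$ dominates itself. By (F1) and (F3), $|g_a|_{w_a}^2\le Cs_a\|J_a\|^2$, while $|f^*|^2_{1/w_a}\le Cs_a^{-1}\log2s_a$. Thus
$$|g_a|_{w_a}|f^*|_{1/w_a}\le C(\|J_a\|^2+\log2s_a).\tag{4.9}$$

**Lemma 4.5.** *For any family $\Gamma$ of contours and any cores $\rho$,*
$$\mu_x(\text{the residue is }\rho,\ \Gamma\text{ occurs})\lesssim\exp\Big(-c\beta\Big(\|\rho-\rho^\circ\|^2+\sum_\Gamma\|\gamma\|^2\Big)\Big).$$
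*For moderate $f$, $\nu_{A,f}(\Gamma\text{ occurs})\le\exp(-c\beta\sum_\Gamma\|\gamma\|^2)$. Under $\mu$, the residue is empty with probability $1-O(n^{-K})$.*

*Proof.* First require that the other contours avoid $\Gamma$. Put $J=\rho-\rho^\circ+\sum_\Gamma\gamma$ and $f=\xi_{\rho^\circ}$. The weight of the event, relative to that of $\{\rho=\rho^\circ\}$, is
$$e^{-\beta H(J)-\beta\langle f,\xi_J\rangle}\sum_{\mathcal C}\Xi_{\mathcal C}(f+\xi_J)\Big/\Xi(x,f),$$
where $\mathcal C$ avoids $\rho$ and $\Gamma$. Since $\Gamma$ avoids $x$, we have $|\langle f,\mathsf m_\gamma\rangle|\le\frac18\|\gamma\|^2$. By Lemma 4.2, the first factor obeys the required bound. By (4.8), (4.9) and Lemma 4.1(i), replacing $f+\xi_J$ by $f$ costs at most $e^{\|J\|^2+O(1)}$. The remaining ratio is at most one.

In general, sum over the closure of the support of $\Gamma$. By Lemma 4.1(i), the sum of $e^{-c\beta\|\gamma\|^2}$ over contours, of any level $l$, within $2R_l$ of a given point tends to zero as $\beta\to\infty$. So the summation costs at most $\exp\sum_\Gamma\|\gamma\|^2$.

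For $\nu_{A,f}$ the proof is the same, without cores and without the $O(1)$ terms. For $\mu$, (4.8) with $f=0$ bounds the probability of a residue $J$ by $e^{-\beta\|J\|^2/4}$, and Lemma 4.1(ii) applies. ∎

In particular, under $\nu_{A,f}$ the contours avoid any given point with probability at least $\frac12$.

Put $Y_e=X(q^e)-X(q)$. We set $Y_e=\infty$ if $q^e$ does not have $m$ cores as in §2.3, each within $n^{1/10}$ of an old one.

**Lemma 4.6.** *The displacement $Y_e$ is determined by the nearest core and by the closure of the endpoints of $e$. Suppose that this core, and each contour of the closure, fits a level $k\le k_n-8$. Then $|Y_e|\le\ell_{k+8}$, and $Y_e=0$ if $\operatorname{dist}(e,x)>\ell_{k+7}$. Consequently, for $s\le n$,*
$$\sum_e\mu_x\big(Y_e\ne0,\ |Y_e|+\operatorname{dist}(e,x)>s\big)\lesssim s^{-K}.\tag{4.10}$$

*Proof.* By Lemma 2.2, contours outside the closure are pruned as before. The closure has at most 25 contours of each level. Together with the new dipole, it is therefore a neutral set fitting level $k+6$. If it is far from the core, it disappears. Otherwise its union with the core fits level $k+8$, and what survives is the new core. Lemmas 4.1 and 4.5 now give (4.10), since $\ell_{k+8}\lesssim\ell_k^2$. ∎

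### 4.4. Removing contours by local moves

A *shape* is a small $\mathbb Z^2$-valued $J=(\gamma,\gamma')$ with one marked point $y$, together with a number $b\in\{0,\pm1\}$. It represents the pair $(\gamma+b\mathbb 1_y,\gamma'+b\mathbb 1_y)$ on $S_J=\{y\}\cup\operatorname{supp}J$. Its level $k$ is the least level which this pair fits.

We say that $q\in\Omega_x$ *contains* $J$ if:

- on $S_J$, $q$ equals $\gamma+b\mathbb 1_y$, and is a sum of contours and, when $b\ne0$, of the core at $y$;
- every other contour, of level $l$, is farther than $R_{k\wedge l}$ from $S_J$, and every other core is farther than $R_k$.

**Lemma 4.7.** *If $q$ contains $J$, there is a path of distinct configurations $q_t$ from $q$ to $q-\gamma$, made of single moves in $B(y,2r_k)$. The differences $q_t-q$ belong to a set of at most $R_k^3$ charges determined by $J$. Let $\mathcal B_J(q)=\max_tH(q_t)-H(q)$. For $1\le p\le\beta$, and shapes whose anchors are more than $10\max R_J$ apart,*
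$$\mu_x\Big[\prod_J\mathbb 1_{\{q\text{ contains }J\}}e^{p\beta\mathcal B_J}\Big]\lesssim\prod_J\exp\big(Cp\beta\sqrt{\sigma_J}+C\sigma_J\big).\tag{4.11}$$

*Proof.* *A path in vacuum.* We may assume $b\ge0$. Consider $\gamma+b\mathbb 1_y$ alone, with energy $\frac12\langle\cdot,G\,\cdot\rangle$. Choose a negative unit charge, and let $\varphi$ be the potential of all the others, whose total charge is $b+1\ge1$.

Away from the positive charges, $\boldsymbol\delta\mathbf d\varphi<0$, so some neighbour has larger $\varphi$. On the boundary of $B(y,r_k)$ an inward neighbour has this property, by (2.1). Moving the chosen charge to such neighbours lowers the energy, and ends in annihilation. Repeat until no negative charge is left. If $b=1$, move the last charge to $y$, at constant energy.

Every neutral $\tilde\gamma$ supported in $B(y,2r_k)$ satisfies $|\langle\tilde\gamma,G\mathbb 1_y\rangle|\le C\|\tilde\gamma\|\sqrt{\sigma_J}$. Hence the intermediate states $\gamma_t+b\mathbb 1_y$ have $\|\gamma_t\|^2\le C\sigma_J$.

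*Detours.* Take the union of the squares $B_j^+$ of the other contours of $q$ of level below $k$. Whenever the moving charge meets a component, let it follow the outer boundary to its last exit, and erase loops. By (G), the component lies in some $B(y_j,R_j/3)$, and $S_J$ does not meet $B(y_j,R_j)$. So by (F2) and (2.1), $\varphi$ oscillates there by at most $C\sqrt{\sigma_J}$. The vacuum energy thus never exceeds its initial value by more than $C\sqrt{\sigma_J}$, and $g_J=\gamma_t-\gamma$ still satisfies $\|g_J\|^2\le C\sigma_J$. This charge is determined by the number of completed annihilations and the position of the moving charge.

*The surrounding gas.* Fix the cores, the closure $\Gamma$ of $\bigcup S_J$, and one step of each path. Put $\tilde J=\rho-\rho^\circ+\sum_\Gamma\tilde\gamma$, and let $q^{\rm r}$ be the sum of the remaining contours. The field of $\tilde J-\gamma$ is harmonic on $B(y,R_k/4)$. By (F1) and (F2),
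$$H(q_t)-H(q)\le C\sqrt{\sigma_J}+\beta^{-10}\big(\sigma_J+|\xi_{\tilde J}|^2_{B(y,R_k/4)}\big)+\langle\xi_{g_J},\xi_{q^{\rm r}}\rangle .$$
The squares $B(y,R_k/4)$ of different shapes are disjoint. The charges $g_J$ do not depend on the signs of the remaining contours, and lie off their squares $B_j$. Also $\|\sum g_J\|^2\le C\sum\sigma_J$ by (F1). We may therefore repeat the proof of Lemma 4.5, including the charges $-pg_J$ in (4.8). Summing over $\rho$, $\Gamma$ and the steps gives (4.11). ∎

## 5. Covariance estimates

### 5.1. Two copies of the system

Let $q,q'$ be independent samples of $\nu_{A,f}$. Alternatively, let them be samples of $\mu_x$ which agree on a set $\Lambda$ and are independent given their common restriction $\eta$; in this case put $A=x$.

Prune $(q,q')$ with $A$ marked. The pruning *fails* if the residue, with the point charges $\rho^\circ$ subtracted in the second case, is large. Otherwise the joint contours, and the parts of the residue around each marked point, are shapes. We call them *nodes*.

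By Lemma 2.2, each node consists of whole contours and cores of $q$ and $q'$, and in the second case $q$ contains it. Exchanging $q$ and $q'$ on a node preserves the joint decomposition, the sum $q+q'$, the restriction $\eta$, and the support of the measure. Moreover,
$$H(q)+H(q')=\tfrac14\|q+q'\|^2+\tfrac14\|q-q'\|^2 .$$
Thus, *given the pair up to exchanges, the exchanges form the spin system (4.3) on $\mathbb T$, with $h=0$ and charges $(\gamma-\gamma')/\sqrt2$.*

Lemmas 4.2(i) and 4.5, Cauchy–Schwarz and Lemma 4.1(ii) give, for distinct shapes,
$$\mathbb P(J_1,J_2,\dots\text{ are nodes})\lesssim e^{-c\beta\sum\|J_a\|^2},\qquad\mathbb P(\text{failure})\lesssim n^{-K}.\tag{5.1}$$

Let $C_1$ be a large absolute constant. For a node $j$ put
$$t(y_j)=\exp\Big(C_1\sum_{i:\,Z_i\supset Z_j}\sigma_i+\beta\mathcal B_j(q)\Big),$$
omitting $\mathcal B_j$ for $\nu_{A,f}$. Put $t=1$ at all other points, and everywhere on failure. Define
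$$t^*(z)=\max_y\big(t(y)-\tfrac1{100}|y-z|\big),\qquad T(z,s)=\sup_{s'\ge s}\ \operatorname*{avg}_{B(z,s')}(t^*)^Q .$$
On a zone $Z$, the function $t^*$ varies by at most a factor 2. A fixed power of it bounds $R_Z$, $C_Z$, $|\mathsf M_Z|$ and the number of nodes in $Z$.

**Lemma 5.1.** *We have $\|t^*(z)\|_{L^K}\lesssim1$. There is $C_0=O(1)$ such that $\|(T(z,s)-C_0)_+\|_{L^K}\lesssim s^{-K}$.*

*Proof.* Sum over the shape at $y$ and over the shapes whose zones contain it. Apply (5.1), and (4.11) after Cauchy–Schwarz. Since $Cp\beta\sqrt{\sigma_J}\le\epsilon\beta\|J\|^2+O(1)$ for any fixed $\epsilon$, Lemma 4.1 shows that $t(y)$ has bounded moments of any prescribed absolute order. So does $t^*$.

Let $\tau(y)$ equal $t(y)^{Q+2}$ when this is at most $s^{1/10}$, and zero otherwise. For an $s^{1/2}$-separated set $S$, the shapes contributing to different points are distinct and far apart. The same calculation gives $\mathbb E\prod_S\tau(y)\le C_2^{|S|+1}$, with $C_2=O(1)$.

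Split $B(z,2s)$ into such sets, each with at least $cs$ points. Expanding the power and using Jensen's inequality,
$$\mathbb E\Big(\operatorname*{avg}_{B(z,2s)}\tau\Big)^j\lesssim(C_2+Cjs^{-9/10})^j .$$
Take $j$ to be a large multiple of $\log s$. Outside an event of probability $O(s^{-K'})$, with $K'$ as large as we wish, this average is at most $3C_2$ and the truncation is inactive. We may also require that no point outside $B(z,2s)$ affects $t^*$ on $B(z,s)$. Then $\sum_{B(z,s)}(t^*)^Q\le C\sum_{B(z,2s)}\tau$. Apply Hölder's inequality on the exceptional event, and sum over dyadic $s$. ∎

### 5.2. Two covariance inequalities

Given at most $m$ centres $z$, a scale $s\ge1$ and $0<\alpha\le1$, define $w_0$ and $w_1$ by
$$w_0^{-1}=\sum_z(s+|\cdot-z|)^{-\alpha},\qquad w_1^{-1}=\sum_z(s+t^*(z)+|\cdot-z|)^{-\alpha}.$$
Since $t^*$ is Lipschitz, $w_0\le w_1\le Ct^*w_0$. For the same reason, $w_1$ and $\mathcal M(t^*)^Q$ vary by bounded factors on each zone. By (F3), both $w_1$ and $w_1(\mathcal M(t^*)^Q)^{1/4}$ are admissible.

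**Proposition 5.2.** *Suppose that $|F_i(q^e)-F_i(q)|\le g_i(e)$ for all $q$ and $e$, and $i=1,2$. Then, under $\nu_{A,f}$ with $f$ moderate,*
$$|\operatorname{Cov}(F_1,F_2)|\lesssim|g_1|_{w_0}|g_2|_{1/w_0}.$$

*Proof.* The covariance equals $\mathbb E[(F_1(q)-F_1(q'))F_2(q)]$. The first factor has mean zero in each spin system. The oscillation of $F_i$ over the spins of $Z$ is at most $(t^*)^C\max_Zg_i$. Apply (4.6) with the weight $w_1$, and then Lemma 5.1. Failure contributes $O(n^{C-K}|g_1||g_2|)$, which is smaller than the stated bound. ∎

Now consider $\mu_x$. For a function $F(q)$, put $F_y=|F_Z|$ if $y$ anchors a maximal zone $Z$, and $F_y=0$ otherwise. Fix $p=2.001$, and let $\|\cdot\|_p$ be the norm conditional on $\eta$. Put $\theta(y)=\mathbb E[(\mathcal M(t^*)^Q)(y)^Q\,|\,\eta]$.

**Proposition 5.3.** *For bounded $F$ and $u$,*
$$|\operatorname{Cov}_x(F,u|\eta)|\lesssim\Big(\sum_yw_0\theta\|F_y\|_p^2\Big)^{1/2}\Big(\sum_y\frac{\mathfrak e(y|\eta)}{w_0(y)}\Big)^{1/2}+\|F\|_\infty\|u\|_\infty\mathbb P(\text{failure}|\eta).\tag{5.2}$$
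*Here $\mathbb E\,\mathfrak e(y|\eta)\le\mathfrak e_x(y)$, where $\mathfrak e_x$ depends on $u$ but not on $F$ or $\Lambda$, and*
$$\sum_x\mu(\Omega_x)\sum_y\mathfrak e_x(y)\lesssim\sum_e\mu\big[c_e(q)(u(q^e)-u(q))^2\big].\tag{5.3}$$

*Proof.* For a node with shape $(\gamma,\gamma')$, let $\Delta_j=|u(q)-u(q-\gamma)|$. The configuration $q-\gamma$ is unchanged by the exchange at $j$. Hence $|u(s^j)-u(s)|\le\Delta_j(s)+\Delta_j(s^j)$.

Applying Lemma 4.3(c) to indicators and integrating over level sets gives its $L^1$ version. Apply that version to signed powers of $u$ minus its median. For $1\le p'\le2$ we obtain, with norms conditional on everything but the spins of $Z$,
$$\|u-E_Zu\|_{L^{p'}}\le C\Big\|(t^*)^C\Big(\sum_{j\text{ in }Z}\Delta_j^2/t(y_j)\Big)^{1/2}\Big\|_{L^{p'}}.\tag{5.4}$$
Set $\mathfrak e(y|\eta)=\mathbb E[\sum_{j:\,y_j=y}\Delta_j^2/t(y)\,|\,\eta]$.

Write the covariance as in Proposition 5.2, and apply (4.4). By symmetry, $F(q')$ is treated in the same way as $F(q)$.

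For the terms with $F_Z$, use Hölder's inequality and (5.4), with $p'$ conjugate to $p$. Since $p'<2$, a second use of Hölder's inequality separates the powers of $t^*$. Cauchy–Schwarz in $y$ gives the bound in (5.2).

For the terms with $v$, use (5.4) with $p'=1$. Then apply Cauchy–Schwarz in $Z$, at each point of the probability space, with the weight $w=w_1(\mathcal M(t^*)^Q)^{1/4}$. This bounds them by a constant times $(\mathbb E[|v|_w^2|\eta])^{1/2}(\sum\mathfrak e/w_0)^{1/2}$. The weight depends on the spins, which is allowed because (4.5) holds for all admissible weights at once. By Hölder's inequality and the stationarity of $\mathcal K$,
$$\mathbb E[|v|_w^2\,|\,\eta]\le C\sum_yw_0\theta\|F_y\|_p^2.$$
This proves (5.2).

Finally, take
$$\mathfrak e_x(y)=\sum_{J\text{ anchored at }y}e^{-C_1\sigma_J}\mu_x\big[\mathbb 1_{\{q\text{ contains }J\}}e^{-\beta\mathcal B_J}(u(q)-u(q-\gamma))^2\big].$$
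Expand the difference along the path of Lemma 4.7. At each step, $\mu(q)e^{-\beta\mathcal B_J}\lesssim\mu(q_t)c_{e_t}(q_t)$. A given move and a given shape arise from at most $R_J^3$ configurations $q$, and the anchor is within $2r_J$ of the move. By Lemma 4.1, the sum over shapes converges for large $C_1$. This proves (5.3). ∎

## 6. Proof of Theorem 3.1

It suffices to consider sequences for which $x/n$ converges. We use Proposition 5.2 with $\alpha=1$.

Let $\psi$ be a smooth cutoff, equal to 1 on $B(0,1)$ and supported in $B(0,2)$. Put
$$u^s=\big(G-G(\lfloor s\rfloor,0)\big)\psi(\cdot/s),\qquad u_i^s=b_iu^s(\cdot-x_i),\qquad u_x=G\rho^\circ .$$
All the fields through which we interpolate below are moderate.

### 6.1. The environment of a dislocation

**Proposition 6.1.** *Under $\mu_x$, the families $(q,(c_e),(Y_e))$ seen from $x_1,\dots,x_m$ converge, in finite-dimensional distributions, to independent families. Their laws $\mu^{b_i}$ depend only on $b_i$, $\beta$ and $a$. Moreover, $\mu_x(\rho=\rho^\circ)$ converges to a positive constant independent of the positions.*

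*Proof.* Under $\mu$, the charges near the $m$ points converge to independent copies of one law. This follows from Propositions 2.1(3) and 5.2, and Lemma 4.5.

Fix $s$, and put $f^s=\mathbf d\sum u_i^s$. Up to a negligible event, $\nu_{x,f^s}$ is $\mu$ weighted by
$$\prod_ie^{-\beta\langle u_i^s,q\rangle}\mathbb 1\{\text{the contours avoid }x_i\}.$$
The exponentials are local and uniformly integrable. By Lemma 4.5, the indicators are approximated uniformly in $n$ by local events. So the local laws under $\nu_{x,f^s}$ converge to a product.

Next, $|\mathbf du_x-f^s|\lesssim(s+\operatorname{dist}(\cdot,x))^{-1}$ pointwise. Interpolate between the two fields, and apply Proposition 5.2 with centres $x$. The expectation of a fixed bounded local function changes by $O(s^{-1/2})$. Hence the local laws under $\nu_{x,\mathbf du_x}$ also converge to a product.

Relative to $\rho^\circ$, the weight of fixed cores $\rho$ is obtained by inserting into $\nu_{x,\mathbf du_x}$ the factor
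$$e^{-\beta(H(\rho)-H(\rho^\circ))}\,e^{-\beta\langle G(\rho-\rho^\circ),q\rangle}\,\mathbb 1\{\text{the contours avoid }\rho\}.$$
The potential of a fixed neutral charge near $x_i$ has gradient $O((1+|\cdot-x_i|)^{-2})$. By (4.8), its pairing with $q$ has bounded exponential moments, and is approximated by cutting off the potential at a large radius. The indicator is again approximately local. So each weight converges to a product over $i$, and the proof of Lemma 4.5 dominates the sum over $\rho$.

The same cutoff applies to $\xi_q(e)$, which determines $c_e$. Lemma 4.6 treats $Y_e$. ∎

### 6.2. Decoupling of scales

Put $\Phi_A(u)=\log(\Xi(A,\mathbf du)/\Xi(\emptyset,0))$. By Proposition 6.1, it remains to show that
$$\Phi_x(u_x)=\tfrac12\beta(1-\kappa)|\mathbf du_x|^2+\text{const}_n+o(1),\tag{6.1}$$
because $2H(\rho^\circ)=|\mathbf du_x|^2=mG(0)+2W(x/n)+o(1)$.

Mixed derivatives of $\Phi_A$ are covariances, and so is the effect of adding a mark. Indeed, marking $z$ changes the expectation of $F$ by at most twice the modulus of its covariance with the event that $z$ is avoided. That event depends only on the charges within $n^{1/10}$ of $z$. By Proposition 5.2, the change is $o(1)$ for $F=\langle u,q\rangle$ whenever $|\mathbf du|^2_{1/w_0}\lesssim n^{-1}\log n$, where $w_0=1+|\cdot-z|$. The same holds when $F$ is the event that a macroscopically distant point is avoided.

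For $0<\epsilon'<\epsilon$, write $u_x=u^{\rm in}+u^{\rm mid}+u^{\rm out}$, where
$$u^{\rm in}=\sum u_i^{\epsilon'n},\qquad u^{\rm in}+u^{\rm mid}=\sum u_i^{\epsilon n}.$$
By Proposition 5.2, the covariance of $\langle u^{\rm in},q\rangle$ and $\langle u^{\rm out},q\rangle$ is $O_\epsilon(\sqrt{\epsilon'})$. Switching off $u^{\rm in}$ and then removing the marks gives
$$\Phi_x(u_x)-\Phi_x\Big(\sum u_i^{\epsilon n}\Big)=\Phi_\emptyset(u^{\rm mid}+u^{\rm out})-\Phi_\emptyset(u^{\rm mid})+O_\epsilon(\sqrt{\epsilon'})+o(1).$$
Proposition 2.1 and Lemma 4.5 evaluate the right side. Since $\langle\mathbf du^{\rm in},\mathbf du^{\rm out}\rangle=O_\epsilon(\epsilon')$, letting $\epsilon'\to0$ shows that the left side equals
$$\tfrac12\beta(1-\kappa)\big(|\mathbf du_x|^2-m|\mathbf du^{\epsilon n}|^2\big)+o(1).$$

Now split each $u_i^{\epsilon n}$ into dyadic differences $u_i^s-u_i^{s/2}$. Consider pieces of scales $s\le s'$ at different dislocations. Centring the weight on the smaller piece shows that their covariance is $O(\sqrt{s/n})$. The sum over pairs is $O(\sqrt\epsilon)$. Switching on the potentials one at a time, and removing the distant marks, we obtain
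$$\Phi_x\Big(\sum u_i^{\epsilon n}\Big)=\sum_i\Phi_{\{x_i\}}(u_i^{\epsilon n})+O(\sqrt\epsilon)+o(1).$$
The sum on the right does not depend on $x$. Comparing two sequences of positions and letting $\epsilon\to0$ proves (6.1), and with it Theorem 3.1. ∎

## 7. Proof of Theorem 3.2

### 7.1. Averaging over the dipoles

Normalise the measure by setting $\langle u,v\rangle_n=n^{-2m}z_n^{-1}\sum_{x\in nU_1}\mu[uv\mathbb 1_{\Omega_x}]$. Let $\mathcal L_n$ be $n^2$ times the generator, killed when $X$ fails to lie in $nU_1$. Let $\mathcal E_n$ be its Dirichlet form. Functions are extended by zero outside $\{X\in nU_1\}$.

Write $\nabla u(q,e)=u(q^e)-u(q)$. Define a measure on moves by $\mathfrak m[\Psi]=\sum_e\langle c_e,\Psi(\cdot,e)\rangle_n$. Call a sequence $u=u_n$ *tame* if $\|u\|_\infty+\mathcal E_n(u)\lesssim1$. Put
$$\bar u(x)=\mu_x[u],\qquad V=n(u-\bar u(X)).$$

Fix $\Lambda$, let $\eta=q|_\Lambda$, and put $\bar u(x,\eta)=\mu_x[u|\eta]$. For an edge $e$ and a position $x'$, set
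$$F=c_e\mathbb 1\{q^e\in\Omega_{x'}\},\qquad\bar F=\mu_x[F|\eta],\qquad\mathfrak r=n\operatorname{Cov}_x(F,u|\eta)/\bar F .$$
Let $\mathfrak r'$ be the same quantity for the reversed move. Detailed balance gives
$$n\big(\bar u(x',\eta^e)-\bar u(x,\eta)\big)=\mathfrak m[n\nabla u\,|\,x,\eta,e,x']+\mathfrak r-\mathfrak r'.\tag{7.1}$$

Let $\varrho=1+\operatorname{dist}(e,\mathbb T\setminus\Lambda)$. Up to a function of $\eta$, the field $\xi_q(e)$ is the pairing of $q$ with a cut-off dipole potential, whose gradient is $O((\varrho+|\cdot-e|)^{-2})$. Since $\log a$ is Lipschitz, a maximal zone anchored at $y$ satisfies
$$|F-E_ZF|\lesssim t^*(y)^C(\varrho+|y-e|)^{-2}(F+E_ZF)+I(y).\tag{7.2}$$
Here $I(y)$ indicates that $Y_e$ depends on the spins of that zone. By Lemma 4.6, this forces $|y-e|\le5t^*(y)$, unless $y$ is the nearest $x_i$. Recall that $F_Z$ is a conditional expectation of $F-E_ZF$.

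**Lemma 7.1.** *Summing over neighbouring $x,x'\in nU_2$,*
$$n^{2-2m}\sum(\bar u(x')-\bar u(x))^2\lesssim\mathcal E_n(u)+o(1)\|u\|_\infty^2 .$$
*In particular, $\mathfrak m[(\nabla V)^2]\lesssim1$ for tame sequences.*

*Proof.* Take $\Lambda=\emptyset$, and let $e$ be the move which carries the point charge from $x_i$ to $x_i'$. With probability bounded below, $\rho=\rho^\circ$, the contours avoid $x_i'$, and $\xi_q(e)$ is bounded. So $\bar F\gtrsim1$, and likewise for the reversed move. By (7.2) and Lemma 5.1, the first factor in (5.2), with centre $e$ and $s=\alpha=1$, is bounded. Square (7.1), sum, and use (5.3) and Theorem 3.1. The last statement follows from (4.10). ∎

### 7.2. Localisation

We must exclude the possibility that distant, slowly relaxing dipoles contribute to the mobility.

Call a bounded function $\Psi$ of a move *local* if, for a fixed $s_0$, it vanishes unless $\operatorname{dist}(e,X)+|Y_e|\le s_0$, and it depends only on $X,e,Y_e$ and the charges within $s_0$ of $X$.

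**Lemma 7.2.** *Let $u$ be tame, and let $\mathsf R$ be a large power of $L$. There are functions $\tilde V$, bounded by $\mathsf R^{1/10}$, which depend only on $X$ and the charges within $4\mathsf R$ of it, such that*
$$\limsup_n\mathfrak m[(\nabla\tilde V)^2]\lesssim1\ \text{ uniformly in }\mathsf R,\qquad\lim_{\mathsf R\to\infty}\limsup_n\big|\mathfrak m[\Psi(\nabla\tilde V-\nabla V)]\big|=0$$
*for every local $\Psi$.*

*Proof.* Tile $\mathbb T$ by cells of side $\mathsf R$, with a uniformly random offset. Choose an integer $r$ uniformly in $[2\mathsf R,3\mathsf R]$. Let $\Lambda$ be the union of the squares of radius $r$ about the centres of the cells containing the $X_i$. Put $V^\Lambda=\mu_X[V|\eta]$. Truncate it at $\pm\mathsf R^{1/10}$, and let $\tilde V$ be the average of the result over the offset and $r$.

We use (5.2) with $\alpha=\frac1{10}$. Its failure term disappears as $n\to\infty$.

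*Step 1: the truncation is rarely active.* Apply (5.2) without conditioning, with centres $x$ and $s=1$, to the function $\operatorname{sign}V^\Lambda$. Interpolation between $L^2$ and $L^\infty$ gives $\sum_y\|F_y\|_p^p\le C$ for its martingale differences. These vanish unless the zone meets $\Lambda$. By Hölder's inequality and Lemma 5.1, the first sum in (5.2) is $O(\mathsf R^{\alpha+2(1-2/p)})$. By (5.3), the $L^1$ norm of $V^\Lambda$ is $O(\mathsf R^{0.06})$. So the truncation acts on a set of measure $O(\mathsf R^{-0.04})$.

*Step 2: exceptional moves.* Fix $x$, $\Lambda$ and an edge $e$ touching $\Lambda$, and let $x_i$ be the nearest dislocation. Use $w_0=(\varrho+|\cdot-e|)^\alpha$.

Suppose that $t^*(e),t^*(x_i)\le\mathsf R^{1/100}$. Then $Y_e$ does not depend on the spins. Indeed, by Lemma 4.6 it vanishes if $|e-x_i|>\mathsf R^{1/2}$. Otherwise the nodes which determine it lie in $\Lambda$, where $q=q'$.

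Also, by Lemma 4.3(a) and (4.6), applied in all external fields, $\xi_q(e)-\xi_{q'}(e)$ is sub-Gaussian in each spin system. Its variance parameter is at most $C\sum_yt^*(y)^2(\varrho+|y-e|)^{-4}$.

By Lemma 5.1, Markov's inequality and the maximal theorem, the following therefore hold outside a set of $\eta$ of probability $O(\mathsf R^{-10})$.

1. The averages of $\theta$ over $B(e,s)$ are $O(\mathsf R^{1/200})$ for all $s$, and $O(1)$ for $s\ge\mathsf R^{1/2}$.
2. $\sum_yw_0\theta\|I(y)\|_p^2\le\mathsf R^{-20}$.
3. With conditional probability at least $1-\mathsf R^{-40}$, we have $Y_e(q)=Y_e(q')$ and, if $\varrho\ge\mathsf R^{1/2}$, also $c_e(q)\le2c_e(q')$.

In (1) we enlarge $Q$, so that $\theta$ also absorbs the powers of $t^*$ in (7.2).

Call a move *regular* if it touches $\Lambda$, has $|Y_e|\le\mathsf R^{1/2}$ and leaves each $X_i$ in its cell, and if both it and its reverse satisfy (1)–(3) and $\bar F\ge\mathsf R^{-10}$. By (3), at most one $x'$ is regular for given $x,\eta,e$.

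Consider the irregular moves which touch $\Lambda$ or change $X$. By (4.10), their total measure, averaged over the offset, is $O(\mathsf R^{-1})$. They contribute $O(\mathsf R^{-4/5})$ to $\mathfrak m[(\nabla\tilde V)^2]$. The other irregular moves do not change $V^\Lambda$.

*Step 3: regular moves.* Put $p_1=2.002$. Since $F$ is bounded,
$$\|F\|_{p_1}^2/\bar F\lesssim\bar F^{2/p_1-1}\le\mathsf R^{1/100}.$$
If $\varrho\ge\mathsf R^{1/2}$, then (3) and conditional independence give $\mu_x(F>4\bar F|\eta)\le2\mathsf R^{-40}$. In that case $\|F\|_{p_1}^2/\bar F\lesssim1$.

Hence (5.2), (7.2) and Hölder's inequality give
$$\bar F\,\mathfrak r^2\lesssim k_\varrho\,\varrho^{\alpha-2}\sum_y\frac{n^2\mathfrak e(y|\eta)}{(\varrho+|y-e|)^{\alpha}},\tag{7.3}$$
up to the failure term. Here $k_\varrho=\mathsf R^{3/200}$ for $\varrho<\mathsf R^{1/2}$, and $k_\varrho=1$ otherwise.

For a fixed offset and edge, each value of $\varrho$ arises from a bounded number of radii $r$. Average (7.3) over $\eta$, and recall that $\mathfrak e_x$ does not depend on $r$. The sum over $e$ of $(\varrho+|y-e|)^{-\alpha}$ is $O(\mathsf R^{2-\alpha})$. Minkowski's inequality and (5.3) give
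$$\limsup_n\Big\|\operatorname*{avg}_r|\mathfrak r|\mathbb 1_{\rm regular}\Big\|_{L^2(\mathfrak m)}\lesssim\sum_{\varrho\le4\mathsf R}\frac{k_\varrho^{1/2}}{\varrho}\Big(\frac\varrho{\mathsf R}\Big)^{\alpha/2}\lesssim1 .\tag{7.4}$$
By reversibility the same holds for $\mathfrak r'$. By (7.1), on regular moves,
$$\nabla V^\Lambda=\mathfrak m[\nabla V|x,\eta,e,x']+\mathfrak r-\mathfrak r'.$$
Truncation only reduces $|\nabla V^\Lambda|$, so (7.4) and Lemma 7.1 prove the first assertion.

For large $\mathsf R$, a local $\Psi$ is a function of $(x,\eta,e,x')$. So it has the same pairing with the conditional expectation as with $\nabla V$. On its support $\varrho\ge\mathsf R/2$, and (7.3) shows that $\mathfrak r$ and $\mathfrak r'$ are $O(\mathsf R^{-1})$ in $L^2$ there. The irregular or truncated moves in its support have vanishing measure, by Steps 1 and 2. This proves the second assertion. ∎

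### 7.3. The cell problem

For the limiting environment $\mu^+$ of Proposition 6.1, put $\mathfrak m^+[\Psi]=\sum_e\mu^+[c_e\Psi]$. For a bounded local function $\chi$ of the charges, let $\nabla\chi$ be its change under a move followed by recentring at the dislocation. Define a matrix $\mathbf D$ by
$$v\cdot\mathbf Dv=\inf_\chi\tfrac12\,\mathfrak m^+\big[(v\cdot Y+\nabla\chi)^2\big],\qquad v\in\mathbb R^2.\tag{7.5}$$
It is finite by (4.10). Let $\Psi^+$ be the componentwise projection of $Y$ onto the orthogonal complement of these gradients. Then
$$\mathbf D=\tfrac12\mathfrak m^+[\Psi^+\otimes\Psi^+]=\tfrac12\mathfrak m^+[\Psi^+\otimes Y].$$
The symmetry $q\mapsto-q$ gives the corresponding objects for $\mu^-$, with the same $\mathbf D$. Put
$$\mathcal Lh=e^{\beta\kappa W}\sum_i\operatorname{div}_i\big(e^{-\beta\kappa W}\mathbf D\,\partial_ih\big).$$

Given $\epsilon\in(0,1)$, choose $\mathbb R^2$-valued bounded local functions $\chi^\pm$ such that $\Psi_\epsilon^\pm=Y+\nabla\chi^\pm$ is within $\epsilon$ of $\Psi^\pm$ in $L^2(\mathfrak m^\pm)$. For $h\in C_c^\infty(U_1)$, define
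$$g_n=h(X/n)+\frac1n\sum_i\partial_ih(X/n)\cdot\chi^{b_i}\big(q(X_i+\cdot)\big).$$
By (4.10), $n\nabla g_n=\sum_i\partial_ih\cdot\Psi_\epsilon^{b_i}+o(1)$ in $L^2(\mathfrak m)$. Theorem 3.1 and Proposition 6.1 then give
$$\lim_n\mathcal E_n(g_n)=\int\sum_i\partial_ih\cdot\mathbf D\,\partial_ih\;e^{-\beta\kappa W}+O(\epsilon).$$
Also $\bar g_n(n\,\cdot)\to h$ uniformly. Lemma 7.1 and lower semicontinuity bound the integral below by a positive multiple of $\int|\nabla h|^2$. Therefore *$\mathbf D$ is positive definite*.

**Lemma 7.3.** *For tame $u$, $\ \limsup_n|\mathcal E_n(g_n,u)+\langle\mathcal Lh(X/n),u\rangle_n|\lesssim\epsilon$.*

*Proof.* Write $u=\bar u(X)+V/n$. By Lemma 7.1, along a subsequence the interpolations of $\bar u(n\,\cdot)$ converge weakly in $H^1(U_1)$ to some $u_\infty$. For each fixed displacement, the difference quotients converge weakly. Their coefficients converge uniformly by Proposition 6.1, and (4.10) controls large displacements. So
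$$\mathcal E_n(g_n,\bar u(X))\to\int\sum_i\partial_ih\cdot\tfrac12\mathfrak m^{b_i}[\Psi_\epsilon^{b_i}\otimes Y]\,\partial_iu_\infty\,e^{-\beta\kappa W}=-\int u_\infty\,\mathcal Lh\,e^{-\beta\kappa W}+O(\epsilon).$$
The last integral is the limit of $\langle\mathcal Lh(X/n),u\rangle_n$.

It remains to bound $\mathfrak m[\partial_ih\cdot\Psi_\epsilon^{b_i}\,\nabla V]$. By (4.10), the first factor is approximated in $L^2$ by local functions. By Lemma 7.2, we may replace $V$ by $\tilde V$, with an error which vanishes as $\mathsf R\to\infty$.

Fix $\mathsf R$. For each of the countably many values of the $m$ local environments, $\tilde V$ is a bounded function of $x/n$. Pass to weak-$*$ limits $\tilde V_\infty$ along a subsequence. These limits are unchanged by bounded lattice shifts of $x$. By Proposition 6.1, the pairing converges to the integral, over positions and over the other $m-1$ independent environments, of
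$$\partial_ih\cdot\mathfrak m^{b_i}\big[\Psi_\epsilon^{b_i}\,\nabla\tilde V_\infty\big].$$
Here $\tilde V_\infty$ is a bounded local function of the $i$th environment, so its gradient is orthogonal to $\Psi^{b_i}$. By lower semicontinuity, this gradient has $L^2$ norm $O(1)$, uniformly in $\mathsf R$. The limit is therefore $O(\epsilon)$. ∎

### 7.4. Conclusion

For $h\in C_c^\infty(U_1)$, let $u_n$ solve
$$(1-\mathcal L_n)u_n=(h-\mathcal Lh)(X/n).$$
The maximum principle and the energy identity show that $u_n$ is tame. So is $v_n=u_n-g_n$, with asymptotic bounds independent of $\epsilon$. Testing the equation against $v_n$ and using Lemma 7.3 gives
$$\limsup_n\big(\langle v_n,v_n\rangle_n+\mathcal E_n(v_n)\big)\lesssim\epsilon .$$

For $\lambda>0$, the set $\{|v_n|>\lambda\}$ thus has 1-capacity at most $O(\epsilon/\lambda^2)+o(1)$. The capacity bounds the squared $L^2$ norm of $q\mapsto\mathbb E_qe^{-\tau}$, where $\tau$ is the rescaled hitting time of this set. Since the initial density is bounded and $\epsilon$ is arbitrary, for every $t_0$,
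$$\sup_{t\le t_0}\big|u_n(q_{n^2t})-h(X(q_{n^2t})/n)\big|\to0\quad\text{in probability}.$$
Both terms are set to zero after killing.

Now $u_n(q_{n^2t})-\int_0^t\mathcal L_nu_n(q_{n^2s})\,ds$ is a martingale, and $\mathcal L_nu_n=u_n-(h-\mathcal Lh)(X/n)$ is uniformly bounded. By [8, Theorems 3.9.1 and 3.9.4], the position processes are tight in the one-point compactification of $U_1$. Every limit solves the martingale problem for $\mathcal L$ on $C_c^\infty(U_1)$.

The coefficients are smooth and elliptic. Hence every limit agrees with the diffusion generated by $\mathcal L$ until it leaves a neighbourhood of $\overline U$ [8, Theorem 4.6.1]. Since $\partial U$ is smooth, stopping on $\partial U$ is almost surely continuous for that diffusion. This gives convergence of the stopped processes.

Finally, rotation by $\pi/2$ preserves the KMC model, and commutes with $X$ up to an error $O(n^{1/10})$. Applying the convergence just proved to rotated initial data shows that $\mathbf D$ commutes with this rotation. Being symmetric and positive definite, $\mathbf D$ equals $D$ times the identity for some $D>0$. Thus $\mathcal L$ is the generator of (1.1), and Theorem 3.2 is proved. ∎
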